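\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\mcl}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ii}{\mathrm i}
\newcommand{\hp}{\mathsf h}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\TV}{d_{\mathsf{TV}}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{A Polynomial-Time Approximation Scheme for\\ Model Selection in Gaussian Mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
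\maketitle

\begin{abstract}
How many Gaussians does an efficient algorithm need in order to describe a mixture of $k$ Gaussians on the line? Known algorithms that output $k$ components take time exponential in $k$, and the polynomial-time algorithm of Liu, Li and Moitra outputs $k\cdot\poly\log(k/\eps)$ components. We show that $(1+\delta)k$ components suffice for every constant $\delta>0$, with no assumption on the means, variances or weights. Given $\wt O(k/\eps^2)$ samples from a distribution that is $\eps$-close to a $k$-component mixture, we find in $\poly(k/\eps)$ time a mixture with at most $(1+\delta)k$ components and total variation error $\eps^{\Omega_\delta(1)}$. With $O_\delta(k)$ components the error is $O_\delta(\eps^{1-\delta})$. This gives a polynomial-time approximation scheme for model selection. The main tool is an analogue of Prony's method for Gaussians of unequal widths. It rests on the fact that the double zeros of a solution of the heat equation behave, quantitatively, like the zeros of a complex polynomial.
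\end{abstract}

\section{Introduction}

A Gaussian mixture model (GMM) is usually fitted in order to obtain a short explanation of the data, and the number of components is the length of that explanation. Estimating this number is the problem of \emph{model selection}. Its algorithmic counterpart is \emph{proper learning}: given samples from a univariate mixture of $k$ Gaussians (a $k$-GMM), output a $k$-GMM that is close to it in total variation. About $k/\eps^2$ samples suffice for error $\eps$. Whether $\poly(k/\eps)$ time suffices has been asked repeatedly; see \cite{LS,LLM}.

Existing algorithms give up one of three things. (1) Those that return $k$ components run in time exponential in $k$ \cite{DK,AJOS,LS}. (2) The fastest ones return a piecewise polynomial, which does not tell us how many components are needed \cite{CDSS,ADLS,CL}. (3) The rest return a GMM with more components: $O(k/\eps^3)$ in \cite{BSZ}, and $k\cdot\poly\log(k/\eps)$ in the work of Liu, Li and Moitra \cite{LLM}. The last bound is the best we know of in the literature, and its authors single out improving it as the main open question.

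The logarithms have a common source. Every Gaussian mixture on a bounded range of parameters can be approximated with about $\log(1/\eps)$ components, and convex methods find such an approximation without using the fact that the target has few components. To do better one must solve a nonlinear system, and \cite{LLM} remarks that this system appears to have no structure that would help to beat brute force. In this paper we exhibit such a structure and use it to bring the overhead down to $1+\delta$.

\subsection{Learning and model selection for GMMs}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\delta\in(0,1)$ there are $c>0$ and an algorithm with the following guarantee. Let $f$ be a distribution with $\TV(f,\mcl M)\le\eps$ for some $k$-GMM $\mcl M$. Given $k$, $\eps$ and $\wt O(k/\eps^2)$ samples from $f$, the algorithm runs in time $\poly(k)\cdot\eps^{-O_\delta(1)}$ and with probability $0.8$ outputs
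\begin{enumerate}
\item[(a)] a GMM with at most $(1+\delta)k$ components at distance $O_\delta(\eps^{c})$ from $f$, and
\item[(b)] a GMM with $O_\delta(k)$ components at distance $O_\delta(\eps^{1-\delta})$ from $f$.
\end{enumerate}
\end{theorem}

The error bounds do not depend on $k$. If there is no noise, we may choose the accuracy parameter polynomially smaller than the desired error.

\begin{corollary}
For every fixed $\delta>0$, arbitrary univariate $k$-GMMs can be learned to total variation error $\eps$, with at most $(1+\delta)k$ components, using $\poly(k/\eps)$ samples and time.
\end{corollary}

For model selection, let $k_f(\eps)$ be the least number of components of a GMM within distance $\eps$ of $f$.

\begin{theorem}\label{thm:select}
Fix $\delta$ and let $c$ be as above. Suppose that $k_f(\eps)\le k_{\max}$. From $\wt O(k_{\max}/\eps^2)$ samples and in $\poly(k_{\max}/\eps)$ time we can compute $\wh k$ such that, with probability $0.8$,
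\[
k_f(C_\delta\eps^c)\le\wh k\le(1+\delta)\,k_f(\eps).
\]
We can also achieve $k_f(C_\delta\eps^{1-\delta})\le\wh k\le C_\delta\, k_f(\eps)$.
\end{theorem}

\begin{remark}
Liu, Li and Moitra conjecture that these problems are hard if the number of components may not be relaxed at all. We do not settle that conjecture. We show that any such hardness, in the noiseless problem, disappears under an arbitrarily small constant-factor relaxation. Our error under noise is also larger than their $\wt O(\eps)$, and we make no attempt to optimize the dependence of the exponents on $\delta$.
\end{remark}

\subsection{Interpolation by Gaussians of unequal widths}

Prony's method writes $2n$ consecutive Fourier coefficients as those of $n$ exponentials. It extends to Gaussians of a common variance, but we know of no extension by linear algebra to unequal variances. We show that there is still a well-behaved interpolation problem, once each Gaussian is allowed a fourth parameter.

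\begin{theorem}\label{thm:pade}
Let $M=2n$, let $y=(y_{M+1},\dots,y_{2M})\in\C^M$ have $\norm y\le1$, and let $0<\eta\le e^{-M}$. In expected time $\eta^{-O(1)}$ we can find real numbers $a_l,b_l,x_l,t_l$ $(1\le l\le n)$ such that
\[
\Big|\,y_j-\sum_{l=1}^n(a_l+\ii b_lj)\,e^{\ii jx_l-j^2t_l/2}\Big|\le\eta\qquad(M<j\le2M).
\]
\end{theorem}

For $t_l>0$ the $l$-th term is the Fourier coefficient of a Gaussian times a linear function. There are $4n$ real equations in $4n$ real unknowns. General methods for such systems take time $n^{\Omega(n)}$, which is superpolynomial in $1/\eta$ when $n$ is of order $\log(1/\eta)$. That is the regime which matters for Theorem~\ref{thm:main}.

\subsection{Related work}

\paragraph{Learning mixtures and model selection.}
Parameter estimation for univariate GMMs requires a number of samples exponential in $k$ \cite{MV}. Li and Schmidt \cite{LS} learn properly and agnostically in time $(k\log\frac1\eps)^{O(k^4)}+\wt O(k/\eps^2)$. For a common variance, moment methods and the nonparametric MLE give sparse estimates efficiently \cite{WY,PW}. Recent work treats proper estimation for fixed $k$ and identity covariance \cite{HC}, and improper estimation in Hellinger distance \cite{CL}. From \cite{LLM} we take the overall plan of first learning an explicit density, localization by Gaussian multipliers, the use of Carath\'eodory's theorem, and dynamic programming over intervals.

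\paragraph{Zeros of solutions of the heat equation.}
The fact that heat flow destroys zeros goes back to Sturm, and the local structure of a multiple zero is well understood \cite{An,PS}. Kalai, Moitra and Valiant \cite{KMV} used it to bound the number of zeros of a combination of Gaussians, and such bounds continue to be useful for identifiability \cite{ZZ}. Lemma~\ref{lem:roots} is a form of this classical theory. As far as we know, the quantitative version (Lemma~\ref{lem:jensen}) and its algorithmic use are new. Homotopy methods have been applied to Gaussian moment equations, where they track complex solutions \cite{LAR}. We track a single real one. Following a random path to avoid ill-conditioned systems is an idea from work on Smale's 17th problem \cite{BP}. Our separation lemma plays the role of the contour argument in Tur\'an's power sum method \cite{Tu}. We also use the counting argument behind well-separated pair decompositions \cite{CK} and the shape of the cells in box decomposition trees \cite{AMNSW}.

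\section{Technical overview}

Write $L\approx\log(1/\eps)$, so that polynomial time means $e^{O(L)}$.

\subsection{Well-conditioned case}

Suppose the components have comparable variances and nearby means. If $k\gg L$, a convex program already returns fewer than $k$ components. If $k\ll L/\log L$, brute force is affordable. The difficulty lies in between.

A linear functional applied to $N(x,t)$ gives a solution $u(x,t)$ of the heat equation. Call $(x,t)$ a \emph{root} of $u$ if $u=u_x=0$ there. All roots have the same orientation, so they obey an argument principle. If $u$ uses $M$ consecutive frequencies, it has exactly $M-1$ roots on a sphere, just like a complex polynomial with $M$ coefficients. By duality, sums of $n$ terms (linear function)$\,\times\,$(Gaussian) behave like rational functions of degree $n$. In particular, the system in Theorem~\ref{thm:pade} generically has exactly one real solution.

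We find this solution by following a random segment from a known instance. To bound the number of steps we prove an analogue of Jensen's formula: the size of $u$ near a point is governed by the product of the distances to its roots. The formula implies that a random segment avoids all badly conditioned instances, and that $e^{O(L)}$ steps suffice.

The solution has signed coefficients, so it is not yet a mixture. However, it confines the true components to a region where a certain product of distances is tiny. At a polynomially coarser accuracy, the Gaussians in this region span a space of dimension at most $(1+\delta)k$. Carath\'eodory's theorem then yields a mixture of that size.

\subsection{Localization}

In general we divide the $(\mu,\sigma)$ half-plane into cells and look at each cell through a Gaussian multiplier. The procedure above recovers the part of the mixture in a cell, unless $\Omega(L)$ components lie nearby. It fails on $O(k/L)$ cells. At a polynomially coarser accuracy, any mixture in a cell can be rewritten with a small multiple of $L$ components, so we can afford to pay for these cells separately.

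We cannot tell directly which cells have failed, since a wrong answer may fit the data locally. We first cut the line into blocks with $O(L^2)$ components each. Within a block there are $O(L)$ failed cells. We group them into a hierarchy of clusters, each described by $O(L)$ bits, and search over hierarchies by dynamic programming.

\subsection{Abstracting away the samples}

As in \cite{LLM}, the samples are used only once.

\begin{theorem}[\cite{CDSS}; see {\cite[Section 2.3]{LLM}}]\label{thm:cdss}
Suppose $f$ is $\eps$-close to a $k$-GMM. From $\wt O(k/\eps^2)$ samples and in $\poly(k/\eps)$ time, one can compute a piecewise polynomial density $f'$, with $O(k\log\frac1\eps)$ pieces of degree $O(\log\frac1\eps)$, such that $\TV(f,f')=O(\eps)$ with probability $0.9$.
\end{theorem}

Call a piecewise polynomial density \emph{explicit}. Running times below suppress a polynomial in its description length. What we actually prove is the next statement, and Theorem~\ref{thm:main} follows by applying it to $f'$.

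\begin{theorem}\label{thm:explicit}
Given an explicit density that is $O(\eps)$-close to a $k$-GMM, mixtures as in (a) and (b) of Theorem~\ref{thm:main} can be computed in time $\poly(k)\eps^{-O_\delta(1)}$ with probability $0.9$.
\end{theorem}

\subsection{Model selection}

\begin{proof}[Proof of Theorem~\ref{thm:select}]
Compute $f'$ by Theorem~\ref{thm:cdss} with parameter $k_{\max}$. Run Theorem~\ref{thm:explicit} on $f'$ for each $k\le k_{\max}$. Among the outputs within the promised distance of $f'$, return the least number of components. The lower bound holds because we have exhibited a mixture. The upper bound follows from the run with $k=k_f(\eps)$.
\end{proof}

\subsection{Paper organization and conventions}

Section~\ref{sec:roots} develops the theory of roots and Section~\ref{sec:pade} proves Theorem~\ref{thm:pade}. Section~\ref{sec:local} recovers one cell and Section~\ref{sec:full} proves Theorem~\ref{thm:explicit}. Section~\ref{sec:tools} contains basic tools and the proof of the Jensen formula.

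We work in the real arithmetic model, with elementary functions. Integrals and convex programs are computed to inverse polynomial accuracy. From now on a \emph{mixture} $g$ is a nonnegative combination of $|g|$ Gaussian densities. Its \emph{weight} need not be $1$; we normalize at the end, which at most doubles the error. The letters $C,c$ denote positive absolute constants that may change from line to line, and subscripts such as $C_\delta$ indicate dependence. For an interval $J$, $aJ$ is the concentric interval of length $a|J|$. The variable $Z$ is standard normal.

\appendix

\section{Roots of Solutions of the Heat Equation}\label{sec:roots}

\subsection{The argument principle}

A function is \emph{caloric} if it is real, real-analytic and satisfies $u_t=u_{xx}/2$. The heat polynomials $\hp_j(x,t)=\E(x+\sqrt tZ)^j$ are examples. If $u(\cdot,t)$ vanishes to order $l$ at $x$, we say that $(x,t)$ is a \emph{root of multiplicity} $\lfloor l/2\rfloor$.

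Fix $M\ge2$. Let $\mcl U$ be the real $2M$-dimensional space of functions
\[
u(x,t)=\operatorname{Re}\sum_{j=M+1}^{2M}a_je^{\ii jx-j^2t/2},\qquad\norm u=\norm a_2,
\]
on the cylinder $(\R/2\pi\mathbb Z)\times\R$. Adding the two \emph{ends} $t=\pm\infty$ gives a sphere $\Sigma$, and we call its other points \emph{finite}. If $j_-$ and $j_+$ are the lowest and highest frequencies present in $u$, we count $+\infty$ as a root of multiplicity $j_--M-1$ and $-\infty$ as a root of multiplicity $2M-j_+$. Roots are always counted with multiplicity.

\begin{lemma}\label{lem:roots}
The roots of a nonzero caloric function are isolated, and a root of multiplicity $s$ is a zero of index $-s$ of the vector field $(u,u_x)$. Every nonzero $u\in\mcl U$ has exactly $M-1$ roots in $\Sigma$, and they depend continuously on $u$. If there is no root at time $t$, then $u(\cdot,t)$ has $2(M+1+\#\{\text{roots later than }t\})$ zeros.
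\end{lemma}

\begin{proof}
As $x$ increases along a root-free horizontal segment, the vector $(u,u_x)$ crosses the axis $\{u=0\}$ clockwise at each zero of $u$. Hence it turns by $-\pi$ per zero.

At a zero of order $l$, parabolic rescalings of $u$ converge to a multiple of $\hp_l$, which has no root other than the origin. On a wide rectangle around the origin, $\hp_l$ has $l$ zeros on the bottom, $l\bmod2$ on the top and none on the sides. So the root is isolated and has index $-\lfloor l/2\rfloor$.

It follows that the number of roots between two root-free circles is half the difference between their numbers of zeros. For large $|t|$ one frequency dominates, so there are $2j_-$ zeros as $t\to+\infty$ and $2j_+$ as $t\to-\infty$. This gives both counts. Continuity follows from the homotopy invariance of the index, applied to small discs around finite roots and to caps around the ends.
\end{proof}

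We record two consequences. First, Rouch\'e's theorem holds: the number of roots in a region is constant along a homotopy that has no root on the boundary. Second, if a rectangle contains $N$ roots and none is on its boundary, then the numbers of zeros of $u$ on its edges satisfy
\begin{equation}\label{eq:rect}
2N=Z_{\rm bottom}-Z_{\rm top}+O(1+Z_{\rm sides}).
\end{equation}

A \emph{divisor} $D$ is a multiset of $|D|$ points of $\Sigma$. We write sums of divisors additively. Let $\mcl U_D$ consist of $0$ and the $u\in\mcl U$ whose roots include $D$. This space is defined by $2|D|$ linear conditions. They are independent when $|D|\le M$, because $\mcl U_D=0$ when $|D|=M$.

Pair $\mcl U$ with $\C^M$ by $\langle u,y\rangle=\operatorname{Re}\sum a_jy_j$, and let $V_D\subset\C^M$ be the annihilator of $\mcl U_D$. It has real dimension $2|D|$. Put
\[
\gamma(x,t)=\big(e^{\ii jx-j^2t/2}\big)_{M<j\le2M}.
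\]
A finite point $\theta$ of multiplicity $s$ contributes the basis vectors $\partial_x^l\gamma(\theta)$, $l<2s$, to $V_D$. We extend the pairing to any caloric $\psi$ by $\langle\psi,\partial_x^l\gamma(\theta)\rangle=\partial_x^l\psi(\theta)$. The \emph{part} of $h\in V_D$ in a region is the sum of its terms at points of that region.

By counting dimensions, $V_D\cap V_{D'}=V_{D\cap D'}$ whenever $|D|+|D'|\le M$. By continuity of roots, a limit of unit vectors of $\mcl U_{D_i}$ with $D_i\to D$ lies in $\mcl U_D$. Hence $V_D$ is continuous in $D$.

\subsection{A Jensen formula}

Give $\Sigma$ the chordal metric $\chi=|z-z'|/\sqrt{(1+|z|^2)(1+|z'|^2)}$ in the coordinate $z=e^{-Mt+\ii x}$. It has diameter $1$. Define
\[
\Phi_D(\theta;\rho)=\sum_{\theta'\in D}\log\frac1{\max(\chi(\theta,\theta'),\rho)},\qquad\Phi_D(\theta)=\Phi_D(\theta;0).
\]
For a finite point $\theta=(x,t)$ and any $\theta'=(x',t')$, let $d(\theta,\theta')=\min(1,|x-x'|+\sqrt{M|t-t'|})$. Let $b(\theta,\theta')$ be $M\min(|t|,|t'|)$ if $t,t'$ have the same sign, and $0$ otherwise. The identity
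\[
\chi^2=\frac{\cosh M(t-t')-\cos(x-x')}{2\cosh Mt\,\cosh Mt'}
\]
gives
\begin{equation}\label{eq:metrics}
b+\log(1/d)-C\le\log(1/\chi)\le b+2\log(1/d)+C.
\end{equation}
For $|D|\le M-1$ put
\[
S_D(\theta,\rho)=\sum_{\theta'\in D}\log\frac1{\max(d(\theta,\theta'),\rho)},\qquad Y_D(t)=\frac12\int_0^tw_D(s)^2\,ds.
\]
Here $w_D(s)=M+1+\#\{\theta'\in D:t'>s\}$ for $s>0$, and $w_D(s)=2M-\#\{\theta'\in D:t'<s\}$ for $s<0$. Adding a point $\theta'$ to $D$ increases $Y_D(t)$ by an amount between $b(\theta,\theta')$ and $2b(\theta,\theta')$. Finally let
\[
\Gamma_u(\theta,\rho)=\max_{l\ge0}|\partial_x^lu(\theta)|\,\rho^l/l!.
\]

\begin{lemma}[Jensen formula]\label{lem:jensen}
Let $u\in\mcl U$ be nonzero with root divisor $D$. For finite $\theta=(x,t)$, $\rho\in(0,1]$ and $\delta\in(0,\frac12]$, writing $S=S_D(\theta,\rho)$,
\[
-(2+\delta)S-(1+\delta)\log\frac1\rho-C_\delta M\le\log\frac{\Gamma_u(\theta,\rho)}{\norm u}+Y_D(t)\le-(2-\delta)S+C_\delta M.
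\]
\end{lemma}

The proof is in Section~\ref{sec:jensenproof}. By monotonicity, the upper bound remains true if $D$ contains only some of the roots.

Write $[u]_\theta=e^{Y_\emptyset(t)}(|u(\theta)|+|u_x(\theta)|)$. For $u\in\mcl U$ we have $[u]_\theta\le e^{CM}\norm u$. In the other direction:

\begin{corollary}\label{cor:minmod}
If $u\in\mcl U$ has root divisor $D$, then $[u]_\theta\ge e^{-C(M+\Phi_D(\theta))}\norm u$.
\end{corollary}

\begin{proof}
Let $\norm u=1$ and $P=M+\Phi_D(\theta)$. By Lemma~\ref{lem:jensen} and \eqref{eq:metrics}, $e^{Y_\emptyset(t)}\Gamma_u(\theta,\rho)\ge e^{-CP}\rho^{3/2}$. The terms with $l\ge2$ contribute at most $e^{CM}\rho^2$. So for $\rho=e^{-C'P}$ with $C'$ large, the maximum is attained at $l\le1$.
\end{proof}

\subsection{Separation and exchange}

The rest of the paper uses the Jensen formula only through two lemmas. The first says that terms on opposite sides of a curve cannot cancel too well.

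\begin{lemma}[Separation]\label{lem:sep}
Let $\varphi:\Sigma\to[-1,1]$ be $1$-Lipschitz with $\max|\varphi|\ge\frac12$, and let $\Omega=\{\varphi>0\}$. Let $A\subset\Omega$ and $B\subset\{\varphi<0\}$ be divisors with $|A|+|B|\le M$, and put $T=\sum_{\theta\in A+B}\log(1/|\varphi(\theta)|)$. For $h_A\in V_A$ and $h_B\in V_B$:
\begin{enumerate}
\item[(i)] $\norm{h_A}\le e^{C(M+T)}\norm{h_A+h_B}$.
\item[(ii)] If $\overline\Omega$ contains no end and $\psi$ is caloric near $\overline\Omega$, then $|\langle\psi,h_A\rangle|\le e^{C(M+T)}\norm{h_A+h_B}\sup_\Omega[\psi]_\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pad $A$ or $B$ with copies of a point where $|\varphi|\ge\frac12$, so that $|A|+|B|=M$. Let $\psi$ be as in (ii), or an element of $\mcl U$ for (i), scaled so that $[\psi]_\theta\le1$ on $\Omega$. There is a unique $u\in\mcl U_B$ such that the roots of $u-\psi$ include $A$. Then $\langle\psi,h_A\rangle=\langle u,h_A+h_B\rangle$, so it is enough to show that $\norm u\le e^{C_1(M+T)}$ for a large constant $C_1$. Suppose not.

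Let $N(\lambda)$ count the points of $A+B$ with $|\varphi|\le\lambda$, and let $N_u(\lambda)$ count the roots of $u$ with $|\varphi|\le\lambda$. We show that
\[
N_u(\lambda)\le N(2\lambda)-1\qquad\text{for }\lambda=1,\tfrac12,\tfrac14,\dots,
\]
which is absurd once $N(2\lambda)=0$. The case $\lambda=1$ is Lemma~\ref{lem:roots}. Assume the inequality for $2\lambda,4\lambda,\dots,1$. Summing these inequalities gives
\[
\sum_{\text{roots }\theta}\log\frac1{\max(|\varphi(\theta)|,\lambda)}\le C(M+T).
\]
By averaging, there is $s\in(\lambda,2\lambda)$, not the value of $\varphi$ at an end, with $\sum_{\text{roots}}\log^+(1/|\varphi(\theta)-s|)\le C(M+T)$. Corollary~\ref{cor:minmod} now gives $[u]_\theta>1$ on $\{\varphi=s\}$. By Rouch\'e's theorem, $u$ and $u-\psi$ have equally many roots in $\{\varphi>s\}$, so $u$ has at least as many roots there as $A$ has points. The roots of $u$ also include $B$. Thus $u$ has at least $M-N(2\lambda)$ roots with $|\varphi|>\lambda$, which completes the induction.
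\end{proof}

When we \emph{separate along} $\partial\Omega$, we take $\varphi$ to be the signed distance to $\partial\Omega$. Taking instead $\varphi=e^{-CM}/2-\chi(\cdot,\theta)$ gives
\begin{equation}\label{eq:angle}
\Phi_E(\theta)\le CM,\ \ |E|<M\quad\Longrightarrow\quad\norm v\le e^{C'M}\dist(v,V_E)\ \text{ for all }v\in V_\theta.
\end{equation}

The second lemma says that a point can be traded for a divisor that is concentrated near it.

\begin{lemma}[Exchange]\label{lem:exch}
Let $Q\ge0$, $\rho\le e^{-C_QM}$ and $|A|+|D|\le M$. Suppose that $\Phi_A(\theta;\rho)\le Q\log(1/\rho)$ and $\Phi_D(\theta)\ge3\log(1/\rho)$. Then $\dist(h,V_{A+D})\le\sqrt\rho\,\norm h$ for all $h\in V_{A+\theta}$.
\end{lemma}

\begin{proof}
We may assume $|A|+|D|<M$. The argument has room to spare, so by continuity we may also assume that $\theta=(x,t)$ is finite. Let $u\in\mcl U_{A+D}$ with $\norm u=1$. Let $D_0$ consist of $M-1-|A|$ copies of the end whose sign is opposite to that of $t$ (either end if $t=0$). Since $\mcl U_A=\mcl U_{A+D_0}\oplus\mcl U_{A+\theta}$, we can write $u=v+w$ accordingly. Then $\langle u,h\rangle=\langle v,h\rangle$, and it suffices to show that $\norm v\le\sqrt\rho$.

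Put $\Lambda=\log(1/\rho)$, $S=S_A(\theta,\rho)\le(Q+1)\Lambda$ and $G=e^{-Y_A(t)-2S}$. Either some point of $D$ has $d(\theta,\theta')\le\rho$, or \eqref{eq:metrics} applies without truncation. In both cases $2S_D(\theta,\rho)+\sum_{\theta'\in D}b(\theta,\theta')\ge2\Lambda$. The same holds with the single point $\theta$ in place of $D$. The root divisor of $v$, if $v\neq0$, is exactly $A+D_0$. Lemma~\ref{lem:jensen} at $(\theta,\rho)$ therefore gives
\[
\Gamma_u+\Gamma_w\le(1+\norm w)\,G\,e^{\delta S-(2-\delta)\Lambda+C_\delta M},\qquad
\Gamma_v\ge\norm v\,G\,e^{-\delta S-(1+\delta)\Lambda-C_\delta M}.
\]
Take $\delta=1/(20(Q+2))$. As $\Gamma_v\le\Gamma_u+\Gamma_w$, we get $\norm v\le\rho^{0.6}(2+\norm v)$, and the claim follows.
\end{proof}

Call two divisors \emph{$\varrho$-close} if some bijection between them moves each point by at most $\varrho$. Taking $A=\emptyset$ in Lemma~\ref{lem:exch}, or moving one point at a time, gives the following.

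\begin{corollary}\label{cor:exch}
Let $r,\varrho\le e^{-CM}$ and $|D|\le M$.
\begin{enumerate}
\item[(i)] If $\Phi_D(\theta)\ge6\log(1/r)$, then $\dist(\gamma(\theta),V_D)\le r\norm{\gamma(\theta)}$.
\item[(ii)] If $|D|\le42$ and $D'$ is $\varrho$-close to $D$, then $\dist(h,V_{D'})\le C\varrho^{1/6}\norm h$ for all $h\in V_D$.
\end{enumerate}
\end{corollary}

\section{Well-Conditioned Case: Interpolation}\label{sec:pade}

In this section we prove Theorem~\ref{thm:pade}. Let $M=2n$, and let $\mcl F_s=\bigcup_{|D|=s}V_D$, which is a closed set. Our goal is to find $n$ distinct finite points $D$ with $\dist(y,V_D)\le\eta$.

\subsection{Existence and stability}

\begin{claim}\label{claim:lift}
Along any path that starts in $\mcl F_n$ and avoids $\mcl F_{n-1}$, each point $z$ lies in $V_{D(z)}$ for a unique divisor $D(z)$ of size $n$, and $D(z)$ varies continuously.
\end{claim}

\begin{proof}
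Divisors of size $n$ form the manifold $\mathbb{CP}^n$. So the pairs $(D,z)$ with $z\in V_D\setminus\mcl F_{n-1}$ form a topological manifold of dimension $4n$. Its projection to $\C^M=\R^{4n}$ is injective, because $V_D\cap V_{D'}=V_{D\cap D'}$. By invariance of domain, it is a homeomorphism onto an open set. That set is $\mcl F_n\setminus\mcl F_{n-1}$, which is also closed in the complement of $\mcl F_{n-1}$.
\end{proof}

For $\Lambda\ge CM$ and $r=e^{-\Lambda}$, define the \emph{congestion}
\[
\Psi_\Lambda(D)=\max_{\theta\in D}\Phi_D(\theta;r).
\]
It is continuous in $D$. Suppose $\Psi_\Lambda(D)\le20\Lambda$. Comparing an arbitrary point $\theta$ with the nearest point of $D$ gives $\Phi_D(\theta;r)\le21\Lambda$. Hence every ball of radius $r$ contains at most $21$ points of $D$, and $\Phi_D(\theta;\varrho)\le21\log(1/\varrho)$ for all $\varrho\le r$.

\begin{lemma}\label{lem:stable}
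Let $|D|=|D'|=n$, both with congestion at most $20\Lambda$, and let $\varrho\le r$. Join two points of $D+D'$ if they are within $\varrho/50$, and call the connected components \emph{clusters}.
\begin{enumerate}
\item[(i)] Each cluster has at most $42$ points and diameter at most $\varrho$. The part of any $h\in V_{D+D'}$ in a cluster has norm at most $\varrho^{-C}\norm h$.
\item[(ii)] If $z\in V_D$, $z'\in V_{D'}$, $\dist(z,\mcl F_{n-1})\ge r$ and $\norm{z-z'}<r\varrho^C$, then $D$ and $D'$ are $\varrho$-close.
\end{enumerate}
\end{lemma}

\begin{proof}
A connected set of $43$ points would lie in a ball of radius $r$, which is impossible. This gives the size and the diameter. For a cluster containing $\theta$, let $\varphi=\varrho/100-\chi(\cdot,\text{cluster})$. Every $\theta'\in D+D'$ has $|\varphi(\theta')|\ge c\max(\chi(\theta,\theta'),\varrho)$. So $T\le C\log(1/\varrho)$ in Lemma~\ref{lem:sep}, which proves (i).

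For (ii), suppose some cluster has fewer points of $D'$ than of $D$. Replace the part of $z$ in that cluster by the part of $z'$. The result lies in $\mcl F_{n-1}$, and by (i) it is at distance less than $r$ from $z$. This is a contradiction, so the counts agree in every cluster.
\end{proof}

\subsection{A random path is well-conditioned}

Let $D_0=\{(2\pi l/n,0):0\le l<n\}$, and let $y_0$ be the unit vector in the direction of $\sum_{\theta\in D_0}\gamma(\theta)$. Let $\xi$ be a Gaussian vector in $\R^{4n}$ with standard deviation $\eta_0=\eta e^{-C_0M}$ in each coordinate. Our path is the segment from $y_0$ to $y_0+\xi$, followed by the segment from $y_0+\xi$ to $y+\xi$. Fix $\Lambda=C_1\log(1/\eta_0)$ and $r=e^{-\Lambda}$. Here $C_0$ and then $C_1$ are large constants.

\begin{lemma}\label{lem:path}
With probability at least $\frac12$, we have $\norm\xi\le\eta/2$, and every $z$ on the path satisfies $\dist(z,\mcl F_{n-1})\ge r$ and $\Psi_\Lambda(D(z))<19\Lambda$.
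\end{lemma}

\begin{proof}
\emph{The first segment.} Let $|D'|=n-1$. On the circle $t=0$, the function $e^{-\Phi_{D'}}$ is the modulus of a polynomial in $e^{\ii x}$ of degree less than $n$ and Mahler measure at least $2^{-n}$. Its mean square over $D_0$ equals its mean square over the circle. So $\Phi_{D'}(\theta)\le n$ for some $\theta\in D_0$. Also $\Phi_{D_0-\theta}(\theta)\le n$. By \eqref{eq:angle}, $\dist(y_0,\mcl F_{n-1})\ge e^{-CM}$.

With probability $0.9$ we have $\norm\xi\le CM\eta_0$. Apply Lemma~\ref{lem:stable}(ii) with $\Lambda_0=C'M$ in place of $\Lambda$. As long as $\Psi_{\Lambda_0}(D(z))\le20\Lambda_0$, the divisor $D(z)$ is $e^{-\Lambda_0}$-close to $D_0$, and this forces $\Psi_{\Lambda_0}(D(z))\le2\Lambda_0$. By continuity, $D(z)$ stays that close to $D_0$ on the whole first segment. In particular $\Psi_\Lambda(D(z))\le2\Lambda$ there.

\emph{Thin sets.} Call $\mcl Y\subset\C^M$ \emph{$\varrho$-thin} if there is a point $\theta_*$ with the following property: for all $z,z'\in\mcl Y$, the vector $z-z'$ is within $\varrho$ of some $V_E$ with $|E|<M$ and $\Phi_E(\theta_*)\le CM$. By \eqref{eq:angle}, the $2\varrho$-neighborhood of such a set meets each plane parallel to $V_{\theta_*}$ in a set of diameter at most $e^{CM}\varrho$. So a given point of the second segment lies in this neighborhood with probability at most $e^{CM}\varrho^2/\eta_0^2$. A union bound over $O(1/\varrho)$ points shows that the segment comes within $\varrho$ of $\mcl Y$ with probability at most $e^{CM}\varrho/\eta_0^2$.

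The average of $\Phi_D$ over the sphere is $O(M)$. Hence there is a fixed net of size $e^{CM}$ that contains, for every $D$ with $|D|\le n$, a point $\theta_*(D)$ where $\Phi_D\le CM$. Classifying by $\theta_*(D)$ and taking $E=D+D'$ covers $\mcl F_{n-1}$ by $e^{CM}$ sets that are $r$-thin.

\emph{Congestion.} Consider the vectors $z$ with $\norm z\le2$ that lie in some $V_D$ with $|D|=n$ and $\Psi_\Lambda(D)=19\Lambda$. Classify them by $\theta_*(D)$, and by a point of an $r$-net of $\Sigma$ near the maximizing point $\theta\in D$. There are $e^{CM}r^{-2}$ classes. Let $(z,D,\theta)$ and $(z',D',\theta')$ be in the same class. Then $\chi(\theta,\theta')\le2r$, so
\[
\Phi_{D'}(\theta)\ge19\Lambda-n\log3\ge18\Lambda,\qquad\Phi_{D-\theta}(\theta;r^6)\le19\cdot6\Lambda.
\]
Lemma~\ref{lem:exch} with $\rho=r^6$ shows that $z$ is within $2r^3$ of $V_E$, where $E=D-\theta+D'$ has size $M-1$. Since $z'\in V_E$, each class is $2r^3$-thin.

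Altogether, the second segment comes within $r$ of $\mcl F_{n-1}$, or meets one of these classes, with probability at most $e^{CM}r/\eta_0^2\le0.1$. Otherwise the congestion, which is continuous along the path, never reaches $19\Lambda$.
\end{proof}

\subsection{Following the path}

\begin{proof}[Proof of Theorem~\ref{thm:pade}]
Assume that the event of Lemma~\ref{lem:path} holds. Let $\varrho=r^{C_2}$ with $C_2$ large, and let $\Delta=r\varrho^C/10$, with $C$ as in Lemma~\ref{lem:stable}. We walk along the path in steps of length at most $\Delta$. At the current point $z$ we maintain a divisor $\wt D$ that is $\varrho$-close to $D(z)$, starting with $D_0$.

We show below how to compute a set $\wh D$ of distinct finite points, $2\varrho$-close to $\wt D$, and a vector $\wh z\in V_{\wh D}$ with $\norm{\wh z-z}\le\Delta$. Both $\wt D$ and $\wh D$ have congestion at most $20\Lambda$. By Lemma~\ref{lem:stable}(ii), $\wh D$ is $\varrho$-close to the divisor of the next point, so we can continue. At the last point, $\wh z$ is within $\eta$ of $y$.

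Split $\wt D$ into clusters $B$ at distance threshold $r/50$. Each has at most $21$ points. Then $\C^M=\bigoplus_BV_{2B}$, and by Lemma~\ref{lem:stable}(i) the associated projections $P_B$ have norm at most $r^{-C}$. Write $z=\sum_Bz_B$, where $z_B$ is the part of $z$ on the points matched to $B$. Suppose $g\in V_E$ with $E$ $2\varrho$-close to $B$. By Corollary~\ref{cor:exch}(ii), $z_B-g$ is within relative distance $C\varrho^{1/6}$ of $V_{2B}$. For $C_2$ large this gives
\begin{equation}\label{eq:block}
\norm{(\mathrm{Id}-P_B)(z_B-g)},\ \ \norm{P_{B'}(z_B-g)}\ \le\ \frac{\norm{z_B-g}}{10n}\qquad(B'\ne B).
\end{equation}
Start with $g_B=0$ for all $B$, and put $X=\max_B\norm{z_B-g_B}$. Applying \eqref{eq:block} to $P_Bz$ shows that initially $X\le r^{-C}$. In each round, simultaneously for all $B$, replace $g_B$ by the minimizer $g$ of
\[
\Big\lVert P_B\Big(z-\sum_{B'\ne B}g_{B'}-g\Big)\Big\rVert.
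\]
Here $g$ ranges over $V_E$, and $E$ ranges over sets of $|B|$ distinct finite points of a grid that are $2\varrho$-close to $B$. By \eqref{eq:block}, the objective is within $X/10$ of $\norm{P_B(z_B-g)}$. By Corollary~\ref{cor:exch}(ii), a grid of size $e^{O(\Lambda)}$ contains a choice for which the latter is at most $\Delta'=\Delta/(4n)$. So the new value of $X$ is at most $(X/5+\Delta')/0.9$. After $O(\Lambda)$ rounds $X\le4\Delta'$, and we take $\wh z=\sum_Bg_B$.

Since $|B|\le21$, each minimization solves $e^{O(\Lambda)}$ least squares problems. The total time is $e^{O(\Lambda)}=\eta^{-O(1)}$. We stop any run that exceeds this bound, check the output, and repeat until it is correct.
\end{proof}

\section{Localization}\label{sec:local}

Let $K$ be a large integer constant, and let $M$ be a multiple of $8$ that is large in terms of $K$. Put $L=KM$ and $H=M\log K$. In this section $f$ is an explicit density, and $\mcl M=\sum_{i\le k}w_iG_i$ is a mixture of weight at most $2$ with $G_i=N(\mu_i,\sigma_i^2)$ and $\norm{f-\mcl M}_1\le e^{M-L}$.

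\subsection{Cells}

Choose $\zeta\in[0,1)$ and $\zeta'\in[1,2)$ uniformly at random. The \emph{cell} of a dyadic interval $I$ is
\[
\{(\mu,\sigma):\ \mu\in I+\zeta|I|,\quad\zeta'/2<\sqrt M\sigma/|I|\le\zeta'\}.
\]
The cells partition the half-plane. Let $f_I$ be the part of $\mcl M$ in the cell of $I$, and let $k_I=|f_I|$.

When discussing a particular $I$, we rescale so that $I=[0,K^{-1/2})$, and we write $v=L\sigma^2$. Following \cite{LLM}, we multiply by $W(\xi)=e^{-L\xi^2/2}$. Completing the square gives $W\cdot N(\mu,\sigma^2)=\alpha N(x,t)$, where
\[
x=\frac\mu{1+v},\qquad Lt=\frac v{1+v},\qquad\alpha=\frac1{\sqrt{1+v}}\,e^{-L\mu^2/(2(1+v))}.
\]
Let $\theta_i=(x_i,t_i)$ and $\alpha_i$ be the values for $G_i$. Components in the cell have $Lt\in(\frac15,\frac45)$ and $\alpha\ge e^{-3M}$.

\begin{definition}
Let $\kappa=e^{-50K}$. A component is \emph{relevant} to $I$ if $\mu^2\le2(1+v)$. A relevant component is \emph{thick} if $v\ge\kappa^{-2}$, \emph{thin} if $v\le\kappa^2$, and a \emph{neighbor} if $Lt\in[0.05,0.95]$. Let $m_I$ be the number of neighbors. We call $I$ \emph{tame} if there is an interval of length $\kappa$ such that at most $N=M/(100K)$ relevant components are neither thick nor thin with mean in that interval. These at most $N$ components are called \emph{exceptional}.
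\end{definition}

These notions do not depend on $\zeta,\zeta'$. Irrelevant components have $\alpha\le e^{-L}$. Relevant ones have $|x|\le\sqrt2$, so they do not wrap around the cylinder. If $I$ is tame, then $k_I\le m_I\le N$.

\begin{claim}\label{claim:count}
We have $\sum_Im_I\le C\sqrt K\,k$, and at most $C_Kk/M$ intervals are not tame.
\end{claim}

\begin{proof}
A component is a neighbor at $O(1)$ scales, and for $O(\sqrt K)$ intervals at each scale. Similarly, it is relevant but neither thick nor thin for at most $C_K$ intervals. So at most $C_Kk/M$ intervals have more than $N/2$ components of this kind.

Any other interval that is not tame has more than $N/2$ means in $[-2,2]$ outside every interval of length $\kappa$. Let $P$ consist of every $\lfloor N/8\rfloor$-th mean in sorted order. Then $P\cap[-2,2]$ contains two points at distance more than $\kappa$. By Lemma~\ref{lem:net}, this happens for at most $C_K|P|\le C_K'k/M$ intervals.
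\end{proof}

\subsection{Recovering one cell}

The next lemma has two versions, corresponding to the two parts of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:cell}
For each $I$ we can compute, in expected time $e^{O(L)}$, a mixture $g_I$ of weight at most $2$ with components in the cell of $I$. If $I$ is tame, then with probability at least $1-Cm_I/M$ it satisfies $\norm{g_I-f_I}_1\le e^{-\ell_0}$, where in the two versions respectively
\begin{enumerate}
\item[(a)] $\ell_0=M$ and $|g_I|\le k_I+Cm_I(\log K)/K$;
\item[(b)] $\ell_0=L-CH$ and $|g_I|\le24Km_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
We describe the algorithm for tame $I$. If some step cannot be carried out, it returns $0$.

\emph{Step 1: remove the thick and thin components.} Compute $y_j=\int e^{\ii j\xi}Wf\,d\xi$ for $M<j\le2M$. The thick points $\theta_i$ are within $C\kappa$ of $\theta'=(0,1/L)$. The thin points that are not exceptional are within $C\kappa$ of a single point $\theta''$ with $t=0$. Since $\frac M8\log\frac1{C\kappa}\ge6L$, Corollary~\ref{cor:exch}(i) gives
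\[
\Big\lVert y-\sum_{i\text{ exceptional}}w_i\alpha_i\gamma(\theta_i)-h_0\Big\rVert\le e^{CM-L}\qquad\text{for some }h_0\in V_{\frac M8\theta'+\frac M8\theta''}.
\]
This representation uses at most $M/2$ points. By Theorem~\ref{thm:pade}, applied to a rescaling of $y$, we find $D_1$ of size $M/2$ and an element of $V_{D_1}$ within $e^{CM-L}$ of $y$.

Choose $a\in[0.1,0.15]$ and $a'\in[0.85,0.9]$ uniformly, and let $\Omega=\{a<Lt<a'\}$. A point at time $t$ is at distance at least $\frac cK\min(1,|Lt-a|,|Lt-a'|)$ from $\partial\Omega$. Resample until $D_1$ contributes at most $CH$ to the quantity $T$ of Lemma~\ref{lem:sep}; each trial succeeds with probability at least $\frac12$. Every other point contributes at most $\log(CK)$, except that the neighbors contribute an additional amount with total expectation $O(m_I)$. By Markov's inequality, $T\le CH$ with probability at least $1-Cm_I/M$.

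Let $h_1$ be the part in $\Omega$ of the element we found. Let $h^*=\sum_{\theta_i\in\Omega}w_i\alpha_i\gamma(\theta_i)$, summed over relevant components. It has $m^*\le m_I$ terms. Define the $j$-th Fourier coefficient of such a combination by pairing it with $e^{\ii jx-j^2t/2}$. Separating along $\partial\Omega$, Lemma~\ref{lem:sep}(ii) shows that the Fourier coefficients of $h_1$ and $h^*$ differ by at most $e^{CH-L}$ for all $1\le j\le2M$.

\emph{Step 2: use few points.} For $m=0,1,\dots,\lfloor N\rfloor$, apply Theorem~\ref{thm:pade} with $M'=2m$ in place of $M$, at accuracy $e^{-L}$, to the Fourier coefficients of $h_1$ in $(M',2M']$. For $m=0$ take the empty divisor. Stop at the first resulting divisor $D_2$ that satisfies $\dist(h_1,V_{D_2})\le e^{C_1H-L}$ in the original space $\C^M$.

We claim that, for $C_1$ large, we stop at some $m\le m^*$. This is clear if $m^*=0$. Otherwise, at $m=m^*$ the computed combination matches $h^*$ on $(M',2M']$ to within $e^{CH-L}$. Apply Lemma~\ref{lem:sep}(ii), with parameter $M'$, to their difference and the region $\{|Mt|<a''\}$. By averaging, some $a''\in[2,3]$ has $T\le M'(\log(M/M')+C)\le CM$. The functions $e^{\ii jx-j^2t/2}$ with $j\le2M$ have size at most $e^{CM}$ in this region. So the part of the computed combination in the region is within $e^{CH-L}$ of $h^*$ in $\C^M$. This proves the claim.

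\emph{Step 3: cut out the cell.} Let $\Omega'$ be the image of the cell in the cylinder. So far we have not used $\zeta,\zeta'$, and a fixed point lies within $\lambda/K$ of $\partial\Omega'$ with probability $O(\lambda)$. The divisor $D_2$ and the vector $h^*$ involve at most $2m_I$ points. So with probability at least $1-Cm_I/M$ we can separate them along $\partial\Omega'$ with $T\le CH$.

Let $h$ be the part in $\Omega'$ of the projection of $h_1$ onto $V_{D_2}$, and let $D=D_2\cap\Omega'$. Let $E$ be the divisor of the $k_I$ components in the cell. Then $h\in V_D$, $|D|\le m_I$, and
\begin{equation}\label{eq:piece}
\Big\lVert h-\sum_{\theta_i\in E}w_i\alpha_i\gamma(\theta_i)\Big\rVert\le\eta:=e^{CH-L}.
\end{equation}

\emph{Step 4: locate the components.} Let $r=e^{-C_2H}$ in version (a) and $r=e^{C_2H-L}$ in version (b), with $C_2$ large. Consider $\theta_j\in E$ with $w_j\ge r$. Let $\rho=\chi(\theta_j,D)$, or $\rho=1$ if $D$ is empty, and suppose $\rho>0$. By averaging, some $\rho'\in[\rho/16,\rho/8]$ gives $T\le\Phi_{D+E}(\theta_j;\rho)+CM$ for $\varphi=\rho'-\chi(\cdot,\theta_j)$.

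The ball $\{\varphi>0\}$ lies in $\{|Mt|\le3\}$ and contains no point of $D$. Apply Lemma~\ref{lem:sep}(ii) to \eqref{eq:piece} with $\psi=1$. Because the weights are nonnegative, we get $w_j\alpha_j\le e^{C(M+T)}\eta$. Hence
\[
\Phi_{D+E}(\theta_j;\rho)\ge c\log(r/\eta)-CM>0.
\]
In particular $D$ is not empty. Form $D^+$ from $D+E$ by moving each $\theta_i\in E$ to the nearest point of $D$. That point is within $3\max(\chi(\theta_j,\theta_i),\rho)$ of $\theta_j$. Therefore
\begin{equation}\label{eq:lemn}
\Phi_{D^+}(\theta_j)\ge c\log(r/\eta)-CM,\qquad|D^+|\le2m_I.
\end{equation}
This also holds when $\rho=0$. If $D$ is empty, we put $D^+=\emptyset$.

We now construct a subspace $V$ such that $\dist(\gamma(\theta_j),V)\le\poly(M)\,r$ for every $\theta_j\in E$ with $w_j\ge r$.

In version (b), the right side of \eqref{eq:lemn} is at least $M$. Take $V=V_{6K\cdot D^+}$, which has dimension at most $24Km_I\le M/4$, and use Corollary~\ref{cor:exch}(i).

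In version (a), the right side of \eqref{eq:lemn} is at least $cL$. Let $p=\lfloor c'K/\log K\rfloor$ with $c'$ small. Repeatedly remove from $D^+$ a group of $p$ points of least diameter, and put one of them into a new divisor $D^-$. While a ball $B(\theta,R)$ has $p$ points left, each removed group has diameter at most $2R$. Hence
\[
|D^+\cap B(\theta,R)|\le p\,|D^-\cap B(\theta,3R)|+p.
\]
Integrate this against $dR/R$ over $[r,1]$. If $\rho>r$, we obtain
\[
\Phi_{D^-}(\theta_j)\ge cL/p-\log(1/r)-CM\ge6\log(1/r),
\]
so Corollary~\ref{cor:exch}(i) applies to $\theta_j$ and $D^-$. If $\rho\le r$, then $\gamma(\theta_j)$ is within $\poly(M)\,r$ of $\gamma(\theta)$ for some $\theta\in D$. Let $V$ be the real span of $V_{D^-}$ and these at most $k_I$ vectors $\gamma(\theta)$. Then $\dim V\le k_I+4m_I/p$.

\emph{Step 5: find a mixture.} In both versions, $V$ is determined by multisets of total size $O(N)$ drawn from $D$. We try all $e^{O(M)}$ possibilities. For each one, take a grid of size $e^{O(L)}$ in the cell and keep the Gaussians with $\dist(\gamma(\theta),V)\le e^Mr$. Find nonnegative weights $\wh w$ on them, of total at most $2$, that minimize $\norm{h-\sum\wh w\alpha\gamma(\theta)}$. Then reduce to $\dim V$ components by Lemma~\ref{lem:cara}. For the correct $V$, rounding the true components with $w_j\ge r$ to the grid shows that the final residual is at most $e^{2M}r$. Let $g_I$ be a mixture with the fewest components among those that achieve this residual. It satisfies the stated bound on $|g_I|$.

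It remains to bound the error in $L^1$. The function
\[
\psi(x,t)=\int\operatorname{sign}(f_I-g_I)\,W^{-1}\,N(x,t)\,d\xi
\]
is caloric, and $[\psi]_\theta\le e^{CM}$ on the rectangle $\{|x|<3/\sqrt K,\ 0.1<Lt<0.9\}$. The vector in $\C^M$ corresponding to $f_I-g_I$ has norm at most $2e^{2M}r$, and pairing it with $\psi$ gives $\norm{f_I-g_I}_1$. It involves at most $M$ points, all inside the rectangle and at distance at least $c/K$ from its boundary. Lemma~\ref{lem:sep}(ii) gives $\norm{f_I-g_I}_1\le e^{CH}r$, with $C$ independent of $C_2$. This proves both versions.
\end{proof}

\section{Learning GMMs: Full Version}\label{sec:full}

\subsection{Mixtures with few components}

\begin{lemma}\label{lem:few}
For every $\delta\in(0,\frac12)$ there is $c_\delta\in(0,\frac12)$ such that the following holds for every constant $A_0$ and all large $L$. Let $f$ be an explicit density within $e^{-L}$ in $L^1$ of a mixture of weight at most $2$ with $k\le A_0L^2$ components. In time $e^{O(L)}$, with an exponent depending on $\delta$ and $A_0$, and with probability $\frac12$, we can compute
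\begin{enumerate}
\item[(a)] a mixture with at most $(1+\delta)k$ components and $L^1$ error at most $e^{-c_\delta L}$, or, if we prefer,
\item[(b)] a mixture with at most $C_\delta k$ components and $L^1$ error at most $e^{-(1-\delta)L}$.
\end{enumerate}
The algorithm does not need to know $k$.
\end{lemma}

We begin by setting up the proof. Choose $K$ so that $(\log K)/\sqrt K$ is a small multiple of $\delta$, and round $L$ down to a multiple of $8K$. Delete the components of weight less than $20e^{-L}$ and call what remains $\mcl M$. We are now in the setting of Section~\ref{sec:local}.

Take the quantiles of $f$ at spacing $e^{-L}$. For each remaining component, both $[\mu-\sigma,\mu-\sigma/2]$ and $[\mu+\sigma/2,\mu+\sigma]$ contain a quantile. Such a pair of quantiles determines the cell of the component up to $O(1)$ choices. So we can list $e^{O(L)}$ \emph{candidate} intervals that include every $I$ with $f_I\ne0$, whatever $\zeta,\zeta'$ are. Run Lemma~\ref{lem:cell} on each candidate, and set $g_I=0$ for all other $I$.

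Let $\mcl S$ be the set of candidates for which the conclusion of Lemma~\ref{lem:cell} fails. By Claim~\ref{claim:count} and Markov's inequality, with probability $0.9$,
\[
|\mcl S|\le C_Kk/M\le s_{\max}=O(L).
\]
Assume this from now on. If $I\notin\mcl S$ and $m_I=0$, then $f_I=g_I=0$. Hence
\begin{equation}\label{eq:good}
\sum_{I\notin\mcl S}\norm{f_I-g_I}_1\le\poly(L)e^{-\ell_0},\qquad
\sum_{I\notin\mcl S}|g_I|\le\begin{cases}(1+\delta/2)k&\text{in version (a)},\\ C_Kk&\text{in version (b)}.\end{cases}
\end{equation}
The algorithm does not know $\mcl S$. The next definition lets it search for $\mcl S$ one cluster at a time. The constant $R$ is large in terms of $K$.

\begin{definition}
For a dyadic interval $J$, let $\mcl T(J)$ be the set of $I\in\mcl S$ with $|I|\le R|J|$ and $\dist(I,J)\le R^2|J|$. We call $J$ a \emph{gate} if $\mcl T(J)$ is nonempty and all of its members lie in $3J$. Let $F_J=\sum_{I\subset5J}f_I$.
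\end{definition}

\begin{claim}\label{claim:gate}
For any $J$ we can compute a function $\wt F_J$ such that, if $J$ is a gate, $\norm{\wt F_J-F_J}_1\le e^{M/2-\ell_0}$.
\end{claim}

\begin{proof}
Let $J^*=50\sqrt KJ$ and $q=f-\sum_{I\not\subset5J}g_I$. If $J$ is a gate, then up to an $L^1$ error of $\poly(L)e^{-\ell_0}$,
\[
q=F_J+\sum_{I\in\mcl S\setminus\mcl T(J)}(f_I-g_I).
\]
By Gaussian tail bounds, $F_J$ has mass $O(e^{-L})$ outside $J^*$. The terms with $|I|\le R|J|$ are far from $J$, and each has mass $O(e^{-L})$ in $2J^*$.

The Gaussians in the other terms have $\sigma\ge R|J|/(2\sqrt M)$. On the complex disc of radius $\sqrt R|J|$ about the center of $J$, they are bounded by $e^{2M/R}/\sigma$. Let $n=\lceil cM\rceil$ with $c$ small. For $R$ large, Taylor expansion shows that the sum of these terms is within $e^{-L}$, in $L^1(2J^*)$, of a polynomial of degree $n$.

Let $P$ be the best $L^1$ approximation of degree $n$ to $q$ on $2J^*\setminus J^*$. The $L^1$ norm of a polynomial of degree $n$ on $2J^*$ is at most $C^n\le e^{M/4}$ times its norm on $2J^*\setminus J^*$. So $\wt F_J=(q-P)1_{2J^*}$ has the required property.
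\end{proof}

Suppose $J,J'$ are gates, $|J'|\le|J|$, and $5J'$ meets $5J$. Then $\mcl T(J')\subset\mcl T(J)$. In particular, the sets $\mcl T(J)$ of gates form a laminar family.

Fix a gate $J$ and write $\mcl T=\mcl T(J)$. Let $\mcl T_1,\dots,\mcl T_p$ be the maximal members of the family that are strictly contained in $\mcl T$. Let $J_i$ be a longest gate with $\mcl T(J_i)=\mcl T_i$, and let $\mcl T_0=\mcl T\setminus\bigcup_{i\ge1}\mcl T_i$. We call $(\mcl T_0;J_1,\dots,J_p)$ the \emph{pattern} of $J$.

Let $\lambda\le3|J|$ be the length of the convex hull of $\bigcup\mcl T$. Some member of $\mcl T$ is not in $\mcl T(J_i)$, so $|J_i|\le\lambda/R$. It follows that the intervals $5J_i$ are disjoint and contained in $5J$. Let $\mcl R$ be the set of candidates $I\subset5J$ that are neither in $\mcl T_0$ nor contained in any $5J_i$. Then $\mcl R\cap\mcl S=\emptyset$, and
\begin{equation}\label{eq:rec}
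F_J=\sum_{i=1}^pF_{J_i}+\sum_{I\in\mcl R}f_I+\sum_{I\in\mcl T_0}f_I.
\end{equation}

\begin{claim}\label{claim:pattern}
We can compute a list of $e^{O(L)}$ tuples that contains the pattern of every gate.
\end{claim}

\begin{proof}
The hull of $\bigcup\mcl T$ is determined by two candidates. It determines $O(1)$ dyadic intervals, of length in $[\lambda,2\lambda)$, that together contain all members of $\mcl T_0$ and all $J_i$. Call these members and the $J_i$ \emph{objects}; there are at most $|\mcl S|$ of them. We show that the objects have $O(|\mcl S|)$ dyadic ancestors of length less than $2\lambda$. The pattern is then a marked binary forest with $O(L)$ nodes, and we can list all such forests.

Apart from $O(1)$ ancestors per object, an ancestor $J'$ is at least four times as long as its object and has $|J'|<\lambda/3$. Then $2J'$ contains a member of $\mcl T$. If $J'$ were a gate, $\mcl T(J')$ would be a proper subset of $\mcl T$ containing the object (if it is in $\mcl T_0$) or $\mcl T_i$ (if it is $J_i$). This contradicts the definition of $\mcl T_0$ or the choice of $J_i$. So some member of $\mcl T(J')$ is not contained in $3J'$. Hence two endpoints of members of $\mcl S$ lie within $2R^2|J'|$ of $J'$ and at least $|J'|/2$ apart. By Lemma~\ref{lem:net}, there are $O(|\mcl S|)$ such $J'$.
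\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Let $\ell=c_1M$ in version (a), where $c_1\le\frac14$ is small in terms of $K$ and $\delta$. Let $\ell=\ell_0-M$ in version (b). By Lemma~\ref{lem:rank}, the Gaussians of one cell lie within $e^{-\ell}$ of a space of dimension $n_*=O(\sqrt{M\ell}+\ell)$. So $n_*|\mcl S|$ is at most $\delta k/2$ in version (a), and at most $C_Kk$ in version (b).

Let $J_0$ be a dyadic interval such that $3J_0$ contains all candidates. We fill a table indexed by pairs $(J,a)$. Here $J$ is $J_0$ or an interval $J_i$ from a listed tuple, and $1\le a\le2s_{\max}$. We process the intervals in order of increasing length.

To fill $(J,a)$, consider each listed tuple for which $|J_i|<|J|$, the $5J_i$ are disjoint subsets of $5J$, and the members of $\mcl T_0$ lie in $5J$ but in no $5J_i$. Define $\mcl R$ as above. By convex programming over a grid, look for a mixture $g$ of weight at most $2$, with components in the cells of $\mcl T_0$, such that
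\[
\Big\lVert\wt F_J-\sum_i\wt F_{J_i}-\sum_{I\in\mcl R}g_I-g\Big\rVert_1\le e^{-\ell}.
\]
If there is one, reduce it to $n_*|\mcl T_0|$ components by Lemma~\ref{lem:cara}. Add to it $\sum_{I\in\mcl R}g_I$ and table entries $(J_i,a_i)$ with $\sum a_i<a$. The best choice of the $a_i$ is a knapsack problem with small integers. Store the resulting mixture with the fewest components over all tuples, if there is any.

By induction, an entry $(J,a)$ is always within $5ae^{-\ell}$ of $\wt F_J$. If $\mcl S\ne\emptyset$, then $J_0$ is a gate and $F_{J_0}=\mcl M$. The recursion from $J_0$ through the true patterns has at most $2|\mcl S|$ nodes. At each node the convex program is feasible, by \eqref{eq:good}, \eqref{eq:rec} and Claim~\ref{claim:gate}. This recursion uses each $g_I$ with $I\notin\mcl S$ once, and spends $n_*$ components on each $I\in\mcl S$. So the entry $(J_0,2s_{\max})$ has at most
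\[
\sum_{I\notin\mcl S}|g_I|+n_*|\mcl S|
\]
components, and is within $O(L)e^{-\ell}$ of $f$. If $\mcl S=\emptyset$, then $\sum_Ig_I$ has these properties. Of these two mixtures, we output the smaller one that passes the distance test.

The error is at most $e^{-c_\delta L}$ in version (a). In version (b) it is at most $e^{CH-L}\le e^{-(1-\delta)L}$. The expected time is $e^{O(L)}$, and we stop at ten times this bound.
\end{proof}

\subsection{Cutting into blocks}

We now reduce to the case $k=O(\log^2\frac1\eps)$. We may assume that $\eps$ is small in terms of $\delta$. Let $L_0=\log(1/\eps)$, $\lambda=3\sqrt{L_0}$ and $k_0=A_1L_0^2$, where $A_1$ is a large multiple of $1/\delta$.

A \emph{block partition} of an interval $J$ is formed recursively in one of three ways. The interval $J$ may be a single block. It may be split into two intervals, each of which is partitioned. Or $J\setminus J'$ may be a block, for a subinterval $J'$ that is then partitioned.

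\begin{lemma}\label{lem:blocks}
Let $\norm{f-\mcl M}_1=O(\eps)$ for a $k$-GMM $\mcl M$. There are a block partition of an interval containing all but $O(\lambda\eps)$ of the mass of $f$, with at most $1+4k/k_0$ blocks $X$, and mixtures $\mcl M_X$ such that
\[
|\mcl M_X|=O(k_0),\qquad\sum_X|\mcl M_X|\le(1+\delta)k,\qquad\sum_X\norm{f1_X-\mcl M_X}_1=O(\lambda\eps).
\]
\end{lemma}

\begin{proof}
Let $K_i=[\mu_i-2\lambda\sigma_i,\mu_i+2\lambda\sigma_i]$, and take an interval that contains every $K_i$ in its interior. If $k\le k_0$, use it as the only block. Otherwise, build an infinite binary tree of intervals by splitting each node at a uniformly random point of its middle third.

Call $i$ \emph{unlucky} if $K_i$ contains the split point of a node of length at least $\sigma_i/\eps$. Until it is first hit, $K_i$ lies in one node of each generation, and the lengths of these nodes decrease geometrically. So $i$ is unlucky with probability $O(\lambda\eps)$. Fix a tree for which the unlucky components have total weight $O(\lambda\eps)$, and discard them.

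\emph{The partition.} Let $\omega=\sum_iG_i$, a measure of total mass at most $k$. A node $J$ with $\omega(J)\le k_0$ becomes a block. Otherwise, follow heavier children down from $J$ to the last node $J'$ with $\omega(J\setminus J')\le k_0$. Make $J\setminus J'$ a block if it is nonempty, and recurse on the two children of $J'$. Each child has $\omega$-mass less than $\omega(J)-k_0$. By induction, the number of such steps is at most $\max(0,2\omega(J)/k_0-1)$. So there are at most $1+4k/k_0$ blocks, each with $\omega(X)\le k_0$.

\emph{The mixtures.} Let $Z_v$ be a Brownian motion started at $\mu_i$, with $v$ running from $\sigma_i^2$ down to $0$. The densities $N(Z_v,v)$ form a martingale, so stopping it writes $G_i$ as an average of Gaussians. Stop when $N(Z_v,v)$ first has mass at least $1-\eps$ in one block, and assign it to that block. Discard the paths that leave $[\mu_i-\lambda\sigma_i,\mu_i+\lambda\sigma_i]$; these have probability $O(\eps)$. The other paths stop almost surely. If the process stops at once, $G_i$ is assigned whole. At most $2k_0$ components are assigned whole to any one block.

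Otherwise the stopped Gaussian $N(\mu,\sigma^2)$ has mass exactly $\eps$ outside its block $X=J\setminus J'$, where $J'$ may be empty. So for one of the nodes $U\in\{J,J'\}$, it has mass at least $\eps/2$ both inside and outside $U$. Hence $\sigma\le|U|/\eps$, and $\mu$ is within $\lambda\sigma$ of an endpoint $p$ of $U$. Then $p\in K_i$, and since $i$ is not unlucky, $\sigma_i\ge\eps|U|$.

Discard the stopped Gaussian if $\sigma<\eps^4|U|$. In that case at least half of its mass lies in the part of $X$ within $\eps^3|U|$ of $p$. We claim that this set has $G_i$-measure $O(\eps)\,G_i(X)$. Indeed, $G_i$ varies by a factor of at most $2$ within $\eps^2|U|$ of $p$. Moreover, siblings in the tree have lengths within a factor of $2$. So on each side of $p$, the length of $X$ within distance $s\le|U|/2$ of $p$ is identically $0$, or equals $(s-|J'|)^+$, or lies in $[s/3,s]$. In each case, multiplying $s$ by $\eps$ multiplies this length by at most $3\eps$. This proves the claim. Summing over blocks and their at most four endpoints, we have discarded weight $O(\eps)$ from each $G_i$.

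The remaining stopped Gaussians in $X$ fall into $O(L_0)$ classes, according to the endpoint $p$ and the dyadic scale of $\sigma$. By Lemma~\ref{lem:rank}, each class lies within $\eps$ of a space of dimension $O(L_0)$. Approximate their average by a finite mixture and apply Lemma~\ref{lem:cara}. This replaces them by $O(L_0^2)$ Gaussians, at relative error $O(\eps)$. Together with the whole components, these form $\mcl M_X$. The total number of components is at most $k+O(k/A_1)\le(1+\delta)k$. Finally, $\sum_X\mcl M_X$ is $O(\lambda\eps)$-close to $f$, and each $\mcl M_X$ has all but an $O(\eps)$ fraction of its mass in $X$.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Take $\delta<\frac12$. Round the endpoints in Lemma~\ref{lem:blocks} to the quantiles of $f$ at spacing $\eps/k$. This gives a block partition of $\R$ and adds $O(\eps)$ to the total error.

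Consider every set $X=J\setminus J'$ with quantile endpoints and $f(X)>0$, and every integer $L\in[\delta L_0/2,L_0]$. Run Lemma~\ref{lem:few} on $f1_X/f(X)$, repeating $O(\log(k/\eps))$ times. The \emph{options} for $X$ are these outputs, multiplied by $f(X)$, together with the zero mixture. For each option we compute its $L^1$ distance from $f1_X$.

Dynamic programming over pairs (interval, number of components) now finds a block partition and one option per block. It minimizes the total error subject to a budget of $(1+\delta)^2k$ components in version (a), or $2C_\delta k$ in version (b). We output the normalized sum of the chosen options. The running time is $\poly(k)\eps^{-O_\delta(1)}$.

To bound the optimum, use the partition of Lemma~\ref{lem:blocks}, and let $e_X=\norm{f1_X-\mcl M_X}_1/f(X)$. Blocks with $e_X>\eps^\delta$ have total mass $O(\lambda\eps^{1-\delta})$, and we give them the zero mixture. For any other block, Lemma~\ref{lem:few} applies with $L=\lfloor\log(1/\max(e_X,\eps))\rfloor$ and $A_0=O_\delta(1)$. With probability $0.9$, every such block therefore has an option with at most $(1+\delta)|\mcl M_X|$ components in version (a), or $C_\delta|\mcl M_X|$ in version (b), and error $O(f(X)(e_X+\eps)^a)$. Here $a=c_\delta$ or $a=1-\delta$ respectively. These options respect the budget. By concavity,
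\[
\sum_Xf(X)(e_X+\eps)^a=O((\lambda\eps)^a).
\]
So the total error is $O(\lambda\eps^a)$. Decreasing $\delta$ and $c_\delta$ by a constant factor absorbs $\lambda$ and gives the theorem.
\end{proof}

\section{Basic Tools}\label{sec:tools}

\subsection{Sparsification and counting}

\begin{lemma}\label{lem:cara}
Suppose vectors $v_1,v_2,\dots,v_m$ lie within $\eta$ of a given space of dimension $n$. Then a nonnegative combination of them of weight $w$ can be efficiently replaced by one with at most $n$ terms and weight at most $w$, at error $2w\eta$.
\end{lemma}

\begin{proof}
Choose $v_i'$ in the space within $\eta$ of $v_i$. Among the nonnegative combinations of the $v_i'$ with the required sum, take a basic solution of least weight.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $\ell\ge1$ and $1\le A\le e^\ell$. The Gaussians with $\sigma\in[s,4s]$ and mean in a given interval of length $As$ lie within $e^{-\ell}$, in $L^1$, of an explicit space of dimension $O(A\sqrt\ell+\ell)$.
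\end{lemma}

\begin{proof}
Enlarge the interval by $C\sqrt\ell\,s$ on both sides. Periodize each Gaussian over the enlarged interval, and keep the frequencies up to $C\sqrt\ell/s$. Both steps have error at most $e^{-\ell}/2$, by Gaussian tail bounds.
\end{proof}

\begin{lemma}\label{lem:net}
Let $P\subset\R$ be finite and $R\ge2$. There are at most $C_R|P|$ dyadic intervals $I$ for which two points of $P$ lie within $R|I|$ of $I$ and at least $|I|/R$ apart.
\end{lemma}

\begin{proof}
Let $P_j=P$ for very negative $j$, and let $P_{j+1}$ be a maximal $2^{j+1}$-separated subset of $P_j$. Every point of $P$ is within $2^{j+1}$ of $P_j$. For $I$ as in the statement, let $j$ be largest with $2^j\le|I|/(8R)$. Then $P_j$ has two distinct points within $2R|I|$ of $I$. One of them is dropped within the next $O(\log R)$ levels, and we charge $I$ to it. Each point is dropped once, so it is charged at most $C_R$ times.
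\end{proof}

We also use the following standard consequence of the two-constants theorem and Jensen's formula for analytic functions \cite{Ra}.

\begin{fact}\label{fact:two}
Let $U\subset\C$ be a domain, and let $K_1,K_2\subset U$ be compact connected sets with more than one point. Let $F$ be analytic with $|F|\le e^a$ on $U$ and $\max_{K_1}|F|\ge e^{-a}$. Then $\max_{K_2}|F|\ge e^{-Ca}$, and $F$ has at most $Ca$ zeros in $K_2$. Here $C$ depends only on $U,K_1,K_2$.
\end{fact}

\subsection{Counting roots near a point}

The next lemma says that if the $l$-th Taylor coefficient dominates over a range of scales, then there are about $l/2$ roots nearby.

\begin{lemma}\label{lem:localcount}
Let $u=\sum_ja_j\hp_j$ with real coefficients. Suppose that $|a_l|=1$, and that for some $\omega\ge0$,
\[
|a_j|\le s^{l-j}\exp\big(\omega(s^{3/2}+s^{-3/2})\big)\qquad\text{for all }j\text{ and all }s>0.
\]
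Put $\lambda=1+l+\omega$. For every $\delta>0$ there are $X\ge3$ and $C_\delta$, depending only on $\delta$, such that $u$ has
\begin{itemize}
\item at most $\lfloor l/2\rfloor+\delta l+C_\delta\omega$ roots in $\{|x|\le1,\ |t|\le1/(2\lambda)\}$, and
\item at least $\lfloor l/2\rfloor-\delta l-C_\delta\omega$ roots in $\{|x|\le2X,\ |t|\le1/\lambda\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Taking $s=\varrho(1+1/\lambda)$ gives $\sum|a_j|\varrho^j\le6\lambda\varrho^le^{4\omega\varrho^{3/2}}$ for $\varrho\ge1$. So for complex $z,t$ with $|z|\le Y$ and $Y\ge1$,
\begin{equation}\label{eq:growth}
|u(z,t)|\le6\lambda\,\E\big[\varrho^le^{4\omega\varrho^{3/2}}\big],\qquad\varrho=Y+\sqrt{|t|}\,|Z|.
\end{equation}
For $|t|\le10/\lambda$ this is at most $e^{C_Y\lambda}$. Also $\max_{|z|=Y}|u(z,0)|\ge Y^l$, by Cauchy's estimate.

\emph{A crude bound.} By Fact~\ref{fact:two} in the variable $z$, there are $x_\pm\in\pm[1,2]$ with $|u(x_\pm,0)|\ge e^{-C\lambda}$. By the same fact in the variable $\lambda t$, there are $t_\pm\in\pm[\frac1{2\lambda},\frac1\lambda]$ with $|u(x_+,t_\pm)|\ge e^{-C\lambda}$. We may choose these so that the resulting rectangle has no root on its boundary. Each edge then has $O(\lambda)$ zeros, and by \eqref{eq:rect} the rectangle has $O(\lambda)$ roots. This proves the lemma when $\omega\ge\beta(l+1)$, for any fixed $\beta>0$.

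It remains to consider a sequence of functions with $\omega/(l+1)\to0$. We show that, for $X$ large, both bounds eventually hold without the term $C_\delta\omega$. We may pass to subsequences. If $l$ is constant, then $u\to\pm\hp_l$ locally uniformly, and both rectangles eventually contain exactly $\lfloor l/2\rfloor$ roots. So assume $l\to\infty$.

\emph{Truncation.} Let $s=(l/(\omega+1))^{2/3}$ and $w=\lceil l/\sqrt{\log s}\rceil=o(l)$, and let $u_0=\sum_{|j-l|\le w}a_j\hp_j$. For $j>l+w$ we have $|a_j|\le s^{-w}|a_j|s^{j-l}$, which we sum as in \eqref{eq:growth}. For $j<l-w$ we have $|a_j|\le s^{-w}e^{2l}$. So for $|z|\le Y$ and $|t|\le1/\lambda$,
\[
|u-u_0|\le s^{-w}e^{C_Yl},
\]
which is smaller than any exponential in $l$. The coefficients of $u_0$ are at most $e^{2\omega}=e^{o(l)}$. Choose root-free times $t_\pm=\pm(1-o(1))/\lambda$ with $|t_\pm|\le1/\lambda$.

\emph{Limiting zero distribution.} Let $I_-=[-2,2]$ and $I_+=[-2\ii,2\ii]$, and let $p_\pm$ be the logarithmic potential of the semicircle law on $I_\pm$. By the classical asymptotics of the zeros of Hermite polynomials \cite{Sz}, $\frac1l\log|\hp_j(z,t_\pm)|\to p_\pm(z)$ locally uniformly off $I_\pm$, uniformly for $|j-l|\le w$.

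Gauss quadrature applied to $u_0(z,0)=\E\,u_0(z+\sqrt{-t_\pm}Z,t_\pm)$ writes $u_0(z,0)$ as an average of values of $u_0(\cdot,t_\pm)$ within distance $3$ of $z$. Hence
\[
\max_{|z|\le Y+3}\tfrac1l\log|u(z,t_\pm)|\ge\log Y-o(1)\qquad\text{for each }Y\ge1.
\]
Along a subsequence, $\frac1l\log|u(\cdot,t_\pm)|$ therefore converges in $L^1_{\rm loc}$ to a subharmonic function $v$. We have $v\le p_\pm$ off $I_\pm$, and by Hartogs' lemma $\max_{|z|=Y+3}v\ge\log Y$. Outside $I_\pm$, the function $v-p_\pm$ is thus subharmonic and nonpositive, with upper limit $0$ at infinity. By the maximum principle it vanishes. So the zeros of $u(\cdot,t_\pm)$, with weight $1/l$ each, converge locally to the semicircle law on $I_\pm$. In particular, in $[-2X,2X]$ there are $o(l)$ real zeros at time $t_+$, and at most $l+o(l)$ at time $t_-$.

\emph{The bottom edge.} We show that $u(\cdot,t_-)$ has at least $l-w$ sign changes in $(-X,X)$. Otherwise, let $q(x)=\prod_i(x-x_i)/(1+|x_i|)$, with one factor per sign change. By orthogonality of Hermite polynomials, $\int u_0(x,t_-)q(x)\,d\nu=0$ for $\nu=N(0,|t_-|)$. We have $|q(x)|\le(1+|x|)^l$ and $|u_0(x,t_-)|\le e^{o(l)}(|x|+3)^{l+w}$. So for large $X$ the range $|x|>X$ contributes at most $e^{-lX^2/4}$.

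On $[-X,X]$ we may replace $u_0$ by $u$, and $uq$ has constant sign there. On the disc $|z-2\ii|\le1$ we have $|q|\ge3^{-l}$ and $p_-\ge0$, so $|uq|\ge e^{-Cl}$ at some point of this disc. Fact~\ref{fact:two} and Cauchy's bound on the derivative give $\int_{-1}^1|uq|\,d\nu\ge e^{-Cl}$, with $C$ independent of $X$. This is a contradiction for large $X$.

\emph{The sides.} The function $u(z,0)/z^l$ is at most $e^{o(l)}$ on $\{1<|z|<3X\}$, and is at least $1$ in modulus somewhere on $|z|=2$. By Fact~\ref{fact:two} there are $x_\pm\in\pm[X,2X]$ with $|u(x_\pm,0)|\ge|x_\pm|^le^{-o(l)}$. We may take the corresponding sides to be root-free. By \eqref{eq:growth} and Cauchy--Schwarz,
\[
|u(x_\pm,t)|\le|x_\pm|^le^{Cl/X^2+o(l)}\qquad\text{for complex }|t|\le3/\lambda.
\]
By Jensen's formula, each side has at most $Cl/X^2+o(l)$ zeros.

Now \eqref{eq:rect} shows that $[x_-,x_+]\times[t_-,t_+]$ contains $l/2+O(l/X^2)+o(l)$ roots. This rectangle lies between the two in the statement, so we are done.
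\end{proof}

\subsection{Proof of the Jensen formula}\label{sec:jensenproof}

\begin{proof}[Proof of Lemma~\ref{lem:jensen}]
Let $m(t)=\max_j|a_j|e^{-j^2t/2}$, where $a_j$ are the Fourier coefficients of $u$. We first estimate $m(t)$, and then descend from scale $1$ to scale $\rho$.

\emph{The vertical direction.} Let $\nu(t)$ be the maximizing frequency. It is nonincreasing, and $(\log m)'=-\nu^2/2$. Put $\Delta(t)=\nu(t-3/M)-\nu(t+3/M)$, so that $\int\Delta\,dt\le6$. We claim that $|w_D(t)-\nu(t)|\le C\Delta(t)$ for almost all $t$. Integrating then gives
\begin{equation}\label{eq:vert}
\log m(t)=\log\norm u-Y_D(t)+O(M).
\end{equation}

By Lemma~\ref{lem:roots}, $2w_D(t)$ is the number of zeros of $u(\cdot,t)$, for almost all $t$. This function is a multiple of $\operatorname{Re}(e^{\ii(\nu x+\alpha)}P(x))$, where $P=\sum_jb_je^{\ii(j-\nu)x}$ and $b_\nu=1$. Comparing with the maximal terms at times $t\pm3/M$ gives $|b_j|\le\min(1,e^{-3(|j-\nu|-\Delta)})$.

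If $\Delta=0$, then $|P-1|$ and $|P'|$ are less than $\frac18$. The phase $\nu x+\arg P$ is then increasing, and there are exactly $2\nu$ zeros.

If $\Delta\ge1$, consider the three trigonometric polynomials
\[
\operatorname{Re}(e^{\pm\ii\pi/4}P)\qquad\text{and}\qquad|P|^2+\nu^{-1}\operatorname{Im}(P'\overline P).
\]
Each has mean at least $\frac12$, and extends to the strip $|\operatorname{Im}x|\le1$ with bound $e^{C\Delta}$. By Fact~\ref{fact:two} they have $O(\Delta)$ real zeros, which cut the circle into $O(\Delta)$ arcs. On each arc, $P$ stays in one quadrant and the phase is monotone. An arc of length $s$ therefore contains $\nu s/\pi+O(1)$ zeros of $u$. This proves the claim.

\emph{The local direction.} Write $\Gamma(R)=\Gamma_u(\theta,R)$. We have $|u(x+z,t)|\le Mm(t)e^{2M|z|}$ for complex $z$, and $\max_x|u(x,t)|\ge m(t)/2$. With Fact~\ref{fact:two}, this gives
\[
\Gamma(1)=m(t)e^{O(M)},\qquad\Gamma(R)\le m(t)e^{CM(1+R)}.
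\]
Let $l(R)$ be the largest maximizing index in $\Gamma(R)$. It is nondecreasing, it satisfies $l(R)\le CM(1+R)$, and
\begin{equation}\label{eq:central}
\log\Gamma(\rho)=\log\Gamma(1)-\Xi,\qquad\text{where }\Xi=\int_\rho^1l(R)\frac{dR}R.
\end{equation}
Define
\[
\omega(R)=\int_{(0,\infty)}\min(s/R,R/s)^{3/2}\,dl(s).
\]
The bound on $l$ gives $\omega(R)\le CM$ for $R\le1$, and $\int_0^1\omega(R)\,dR/R\le CM$. We also have $|l(sR)-l(R)|\le\omega(R)\max(s,1/s)^{3/2}$. Integrating this in $s$ shows that the function
\[
(x',t')\mapsto u(x+Rx',t+R^2t')/\Gamma(R)
\]
satisfies the hypothesis of Lemma~\ref{lem:localcount} with $l=l(R)$ and $\omega=\omega(R)$.

Let $d_1\le\dots\le d_{M-1}$ be the distances $d(\theta,\theta')$ to the roots. For $R\le1$ we have $\lambda\le CM$, so the smaller rectangle of Lemma~\ref{lem:localcount} contains all roots with $d_i\le cR$. Hence $\#\{i:d_i\le cR\}\le(\frac12+\delta)l(R)+C_\delta\omega(R)$. Integrating against $dR/R$ gives
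\[
S\le(\tfrac12+\delta)\Xi+C_\delta M.
\]

For the converse, let $n(R)$ be the lower bound of Lemma~\ref{lem:localcount}, rounded up, and take $R\le1/X$, so that the larger rectangle embeds in the cylinder. If $n(R)\ge i$, then $\lambda\ge i$, and so $d_i\le3XR\sqrt{M/i}$. Therefore
\[
\int_\rho^{1/X}n(R)\frac{dR}R\le\sum_{i<M}\Big(\log\frac1{\max(d_i,\rho)}+\log\big(3X\sqrt{M/i}\big)\Big)\le S+C_\delta M
\]
whenever $\rho\le1/X$. The range $[1/X,1]$ contributes at most $C_\delta M$ to $\Xi$. Since $n(R)\ge(\frac12-\delta)l(R)-\frac12-C_\delta\omega(R)$, we conclude that
\[
(\tfrac12-\delta)\Xi\le S+\tfrac12\log(1/\rho)+C_\delta M.
\]
Substituting the two bounds on $\Xi$ into \eqref{eq:central}, using \eqref{eq:vert}, and decreasing $\delta$ by a constant factor proves the lemma.
\end{proof}

\end{document}
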